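\documentclass[11pt,twoside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pps}[thm]{Proposition}
\newtheorem{csq}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\identity}{id}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tM}{\widetilde{M}}

\title[Energy and the marked length spectrum]{On the energy of harmonic maps and the marked length spectrum}
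\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed Riemannian manifold, let $\rho$ be an isometric action of $\pi_1(M)$ on the real hyperbolic space $\HH^k$, and let $L$ be the supremum of the ratios between the translation lengths of $\rho$ and the lengths in $M$. We prove that the mean of $|d\phi|^2$ is at most $kL^2$ for every equivariant harmonic map $\phi$, with equality exactly when $\phi$ is constant or, up to scale, a Riemannian submersion. The proof extends to targets of variable negative curvature, under an explicit bound on the conformal distortion of $\phi$. As a consequence, every closed negatively curved manifold is determined by its marked length spectrum among the metrics without conjugate points whose conformal class is close to its own, with no restriction on the conformal factor. The Burns--Katok conjecture would follow if the distortion bound could be removed; we do not achieve this.
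\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

\subsection{Context}

The marked length spectrum of a closed Riemannian manifold $(M,g)$ is the function $\ell_g$ which assigns to $\gamma\in\Gamma=\pi_1(M)$ the least length of a loop freely homotopic to $\gamma$. Burns and Katok \cite{BK85} conjectured that a negatively curved metric is determined by $\ell_g$ up to isometry. This was proved for surfaces by Otal \cite{Ota90} and Croke \cite{Cro90}. In higher dimensions it is known within a conformal class, by Katok \cite{Kat88}; when one of the metrics is locally symmetric, by Hamenst\"adt \cite{Ham99} and Besson--Courtois--Gallot \cite{BCG95}; and for metrics which are $\mathcal{C}^N$-close with $N$ large, by Guillarmou--Lefeuvre \cite{GL19} (see also \cite{GKL22}). A companion problem of Croke--Dairbekov--Sharafutdinov \cite{CDS00} asks whether $\ell_g\geq\ell_{g_0}$ implies $\vol(g)\geq\vol(g_0)$ when $g_0$ is negatively curved. For this we refer to \cite{CD04} in dimension two and to \cite{GL19} for nearby metrics.

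One way of comparing two metrics is to study the harmonic map between them. Croke and Fathi \cite{CF90} bounded its energy \emph{from below} by means of the geodesic flows. Their inequality implies that if two negatively curved metrics in dimension $n$ have the same marked length spectrum, then the mean of $|d\phi|^2$ is at least $n$ for any map $\phi$ homotopic to the identity, and equals $n$ only for an isometry. The Burns--Katok conjecture therefore amounts to an \emph{upper} bound for the energy.

Such a bound makes sense for any isometric action $\rho$ of $\Gamma$ on a Hadamard manifold $X$. Write $\ell_\rho(\gamma)=\inf_{y\in X} d(y,\rho(\gamma)y)$ and
$$L(\rho)=\sup_{\gamma\neq 1}\frac{\ell_\rho(\gamma)}{\ell_g(\gamma)},$$
with $L(\rho)=0$ if $\Gamma$ is trivial. We are led to the following.

\begin{qst} \label{qst_energy}
Let $X$ be a negatively curved Hadamard manifold. Does every $\rho$-equivariant harmonic map $\phi:\tM\to X$ satisfy
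\begin{equation} \label{eq:main}
\frac{1}{\vol(g)}\int_M|d\phi|^2\,d\!\vol_g\leq \dim X\cdot L(\rho)^2\ ?
\end{equation}
\end{qst}

For a Euclidean space on which $\Gamma$ acts by translations, \eqref{eq:main} is the classical comparison between the $L^2$ norm and the comass norm on $H^1(M,\R)$; see \cite{BI95,BCIK07} for its role in sharp volume inequalities. For curved targets, $L(\rho)$ has mostly been compared with the best Lipschitz constant of an equivariant map. The two agree between closed hyperbolic surfaces, by Thurston \cite{Thu98}, but they may differ even when both source and target are real hyperbolic, as shown by Gu\'eritaud--Kassel \cite{GK17}. For $X=\HH^k$, the extension theorem of Lang--Pavlovi\'c--Schroeder \cite{LPS00} bounds their ratio in terms of $k$, and related estimates for finite sets of isometries appear in \cite{Ore18,BF21}. These results do not give the constant in \eqref{eq:main}, and the application to rigidity needs that exact constant.

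\subsection{Main result}

We answer Question \ref{qst_energy} for real hyperbolic targets. Nothing is assumed about the dimension or the curvature of $M$, and $\rho$ need not be discrete or faithful.

\begin{thm} \label{thm_main}
Let $(M,g)$ be a closed Riemannian manifold, $k\geq2$, $\rho:\Gamma\to\Isom(\HH^k)$ a homomorphism and $\phi:\tM\to\HH^k$ a $\rho$-equivariant harmonic map. Then
$$\frac{1}{\vol(g)}\int_M|d\phi|^2\,d\!\vol_g\leq k\,L(\rho)^2.$$
Equality holds if and only if $d\phi\circ d\phi^*=c^2\identity$ for some constant $c\geq0$.
\end{thm}

Equality is attained, for instance, by the projection of a Riemannian product onto a closed hyperbolic factor of dimension $k$. The description of the extremal maps is similar to the one obtained in \cite{BCIK07} for maps to tori. If the map is not required to be harmonic, the estimate can be made to hold at every point.

\begin{thm} \label{thm_pointwise}
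Assume that $\rho:\Gamma\to\Isom(\HH^k)$ fixes no point at infinity. For every $\varepsilon>0$ there is a smooth $\rho$-equivariant map $\phi:\tM\to\HH^k$ such that $|d\phi|^2\leq k\,L(\rho)^2+\varepsilon$ everywhere.
\end{thm}

The barycenter methods of \cite{BCG95,BI13} give sharp bounds on the Jacobian of a map. Theorem \ref{thm_pointwise} gives a sharp bound on its Hilbert--Schmidt norm, which controls both the Jacobian and the Lipschitz constant.

\subsection{Generalization}

Let $0<\delta\leq1$. We say that a Riemannian manifold is \emph{pointwise $\delta$-pinched} if there is a continuous function $\kappa$, with $\inf\kappa>0$, such that the sectional curvatures at each point $y$ lie in $[-\kappa(y),-\delta\kappa(y)]$. Every closed negatively curved manifold has this property for some $\delta$. We set
$$K(\delta)=\frac{1+\sqrt\delta}{1-\sqrt\delta}\in(1,+\infty].$$
A map $\phi$ has \emph{distortion at most $K$} if $|d\phi_x^*e|\leq K|d\phi_x^*e'|$ for all $x$ and all unit vectors $e,e'$ at $\phi(x)$. For $K=+\infty$ we impose no condition. For a diffeomorphism, this is the usual bound on the ratio of the singular values of $d\phi$.

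Given a smooth function $w>0$ on $M$, we call $\phi$ \emph{$w$-harmonic} if it is a critical point of $\int_M|d\phi|^2w\,d\!\vol_g$.

\begin{thm} \label{thm_pinched}
Let $X$ be a pointwise $\delta$-pinched Hadamard manifold of dimension $k\geq 2$, and let $\phi:\tM\to X$ be a $\rho$-equivariant $w$-harmonic map of distortion at most $K(\delta)$. Then
\begin{equation} \label{eq:weighted}
\int_M|d\phi|^2w\,d\!\vol_g\leq k\,L(\rho)^2\int_Mw\,d\!\vol_g,
\end{equation}
with equality if and only if $d\phi\circ d\phi^*=c^2\identity$ for some constant $c\geq0$. In this case $c=L(\rho)$.
\end{thm}

The weight allows us to treat $p$-harmonic maps, $p\geq2$. By this we mean smooth critical points of $\int|d\phi|^p$, whose differential vanishes nowhere if $p>2$.

\begin{thm} \label{thm_mls}
Let $g_0$ be a pointwise $\delta$-pinched metric on a closed manifold $M$ of dimension $n\geq2$, and let $g$ be any metric with $\ell_g\geq\ell_{g_0}$. Assume that the identity is homotopic to a $p$-harmonic map $\phi:(M,g)\to(M,g_0)$ of distortion at most $K(\delta)$.
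\begin{itemize}
\item[(1)] If $p\geq n$, then $\vol(g)\geq\vol(g_0)$, with equality if and only if $\phi$ is an isometry.
\item[(2)] If $g$ has no conjugate points and $\ell_g=\ell_{g_0}$, then $\phi$ is an isometry.
\end{itemize}
\end{thm}

When $g_0$ is real hyperbolic, the harmonic map of Eells--Sampson \cite{ES64} satisfies the assumption. Item (2) then gives a proof of the real hyperbolic case of \cite{Ham99} which uses neither entropy nor the equality of volumes.

For $p=n$, the assumption depends only on the conformal class of $g$. This gives the following result, valid in every dimension and for every pinching.

\begin{csq} \label{cor_conformal}
Let $(M,g_0)$ be a closed negatively curved manifold and $0<\alpha<1$. There is a neighborhood $\mathcal{U}$ of $g_0$ in the space of smooth metrics, for the $\mathcal{C}^{1,\alpha}$ topology, with the following property. Let $g=e^{2u}h$, where $h\in\mathcal{U}$ and $u\in\mathcal{C}^\infty(M)$ is arbitrary.
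\begin{itemize}
\item[(1)] If $\ell_g\geq\ell_{g_0}$, then $\vol(g)\geq\vol(g_0)$, with equality only if $g$ and $g_0$ are isometric.
\item[(2)] If $g$ has no conjugate points and $\ell_g=\ell_{g_0}$, then $g$ and $g_0$ are isometric.
\end{itemize}
\end{csq}

The case $h=g_0$ is Katok's theorem. The case $u=0$ is the negatively curved case of the local theorems of \cite{GL19}, in a weaker topology.

\subsection{Strategy of proof}

We attach to $\phi$ a flow on the space of pairs $(x,e)$, where $e$ is a unit vector at $\phi(x)$. The point $x$ moves with velocity $d\phi^*e$, and $e$ is carried by parallel transport, as in a frame flow. This flow preserves the volume exactly when $\phi$ is harmonic.

Along an orbit, the curve $y=\phi(x)$ satisfies $\langle\dot y,e\rangle=|\dot x|^2$. The main geometric step is to show that the endpoints of $y$ are at distance at least $\int\langle\dot y,e\rangle\,dt$, although $y$ is not a geodesic. In $\HH^k$ this holds because $e$ describes a causal curve in de Sitter space. In variable curvature we follow the hypersurfaces $\exp_y(e^\perp)$, which move forward fast enough when the angle between $\dot y$ and $e$ is small compared to the pinching.

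The same distance is at most $L(\rho)\int|\dot x|\,dt$, up to an additive constant. Averaging over all orbits, we find that the mean of $|\dot x|^2$ is at most $L(\rho)$ times the mean of $|\dot x|$, and we conclude by the Cauchy--Schwarz inequality.

\subsection{Possible generalizations}

We do not answer Question \ref{qst_energy} for all negatively curved targets, and we do not settle the Burns--Katok conjecture. The distortion bound is used only to verify the angle condition of Proposition \ref{pps_rolling_pinched}. That proposition concerns every orbit of our flow, whereas the argument only needs its conclusion on average over the orbits. Such an averaged estimate for arbitrary harmonic maps would imply the conjecture, through the proof of Theorem \ref{thm_mls}. We do not know whether it holds.

\subsection{Organization of the paper}

Section \ref{sec:background} collects the facts we need about weighted harmonic maps and translation lengths. In Section \ref{sec:flow} we construct the flow and reduce \eqref{eq:weighted} to a distance estimate along its orbits. Theorems \ref{thm_main} and \ref{thm_pointwise} are proved in Section \ref{sec:proof_main}, and the results in variable curvature in Section \ref{sec:generalizations}.

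\bigskip

\paragraph{\textbf{Conventions and notations}} \

Manifolds are connected, and manifolds, metrics and maps are smooth unless stated otherwise. We write $|d\phi|$ for the Hilbert--Schmidt norm of $d\phi$ and $d\phi^*$ for its adjoint. Objects on the universal cover $\tM$ which are $\Gamma$-invariant are identified with objects on $M$. The letter $C$ denotes constants which may change from line to line.

\section{Background} \label{sec:background}

In this section and the next, $X$ is a Hadamard manifold of dimension $k\geq 2$ whose sectional curvature is bounded above by a negative constant, and $\rho:\Gamma\to\Isom(X)$ is a homomorphism.

\subsection{Weighted harmonic maps}

An equivariant map $\phi:\tM\to X$ is $w$-harmonic if and only if its weighted tension field
$$\tau_w(\phi)=\tr\nabla d\phi+d\phi(\nabla\log w)$$
vanishes. In particular, a $p$-harmonic map is $w$-harmonic for $w=|d\phi|^{p-2}$.

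\begin{lem} \label{lem_existence}
If $X=\HH^k$ and $\rho$ fixes no point at infinity, then for every smooth $w>0$ there is an equivariant $w$-harmonic map.
\end{lem}

\begin{proof}
For $w=1$, this is the existence theorem of \cite{Cor88,Lab91}. We apply it to $M\times S^1$ with the metric $g+w^2d\theta^2$, and to the representation which is trivial on $\pi_1(S^1)$. We obtain an equivariant harmonic map $\phi:\tM\times S^1\to\HH^k$.

Rotations of $S^1$ are isometries, so $V=\partial_\theta\phi$ solves the linearized harmonic map equation. Pairing this equation with $V$ and integrating gives $\int|\nabla V|^2\leq0$, since the target has nonpositive curvature. Hence each circle $\{x\}\times S^1$ is sent to a closed geodesic of $\HH^k$, that is, to a point. Thus $\phi$ does not depend on $\theta$, and the harmonic map equation reduces to $\tau_w(\phi)=0$.
\end{proof}

We also use three classical properties of Hadamard manifolds, for which we refer to \cite{BH99,Kar77,Stu03}. The maps $\exp_y^{-1}:X\to T_yX$ are $1$-Lipschitz. The squared norm of a Jacobi field is a convex function. Finally, a bounded measurable map $f$ from a probability space to $X$ has a barycenter $\operatorname{bar}(f)$, which depends smoothly on parameters, commutes with isometries and satisfies
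\begin{equation} \label{eq:barycenter}
d(\operatorname{bar}(f),\operatorname{bar}(f'))\leq\int d(f,f').
\end{equation}

\subsection{Translation lengths}

If $\gamma$ is an isometry of a metric space $Z$, we put $\ell_Z(\gamma)=\inf_zd(z,\gamma z)$. For the deck action on $\tM$ this is $\ell_g(\gamma)$. If $\phi$ is equivariant and $c$-Lipschitz, then $\ell_\rho\leq c\,\ell_g$, so that $L(\rho)\leq c$. In particular $L(\rho)$ is finite.

If $Z$ is Gromov hyperbolic, there is a constant $C_Z$ such that, for all $o\in Z$ and all isometries $\gamma$,
\begin{equation} \label{eq:translation}
\ell_Z(\gamma)\geq d(o,\gamma^2o)-d(o,\gamma o)-C_Z=d(o,\gamma o)-2(\gamma o\,|\,\gamma^{-1}o)_o-C_Z,
\end{equation}
where $(\cdot\,|\,\cdot)_o$ is the Gromov product; see \cite{Ore18}. The next lemma is a well-known argument in the spirit of \cite{AMS95}.

\begin{lem} \label{lem_ams}
Let $\Gamma$ act isometrically on a metric space $Z'$ and on a proper geodesic Gromov hyperbolic space $Z$. Assume that $\Gamma$ fixes no point of $\partial Z$ and that $\ell_Z\leq L\,\ell_{Z'}$ for some $L\geq 0$. Then, for $o\in Z$ and $o'\in Z'$, there is a constant $C$ such that
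$$\forall\gamma\in\Gamma,\quad d(o,\gamma o)\leq L\,d(o',\gamma o')+C.$$
\end{lem}

\begin{proof}
Suppose that $d(o,\gamma_jo)-L\,d(o',\gamma_jo')\to+\infty$. After extraction, $\gamma_j^{\pm1}o\to\xi^\pm\in\partial Z$. There is $\sigma\in\Gamma$ with $\sigma\xi^+\neq\xi^-$, since otherwise the orbit of $\xi^+$ would be a single point. Put $\eta_j=\sigma\gamma_j$. Then $\eta_jo\to\sigma\xi^+$ and $\eta_j^{-1}o\to\xi^-$, so the Gromov products $(\eta_jo\,|\,\eta_j^{-1}o)_o$ are bounded. By \eqref{eq:translation},
$$d(o,\gamma_jo)-C\leq\ell_Z(\eta_j)\leq L\,\ell_{Z'}(\eta_j)\leq L\,d(o',\gamma_jo')+C,$$
which is a contradiction.
\end{proof}

\begin{csq} \label{cor_coarse}
Let $\phi:\tM\to X$ be equivariant and $w$-harmonic. There is a constant $C$ such that
$$\forall x,x'\in\tM,\quad d(\phi(x),\phi(x'))\leq L(\rho)\,d(x,x')+C.$$
\end{csq}

\begin{proof}
As $M$ is compact, it is enough to treat the case where $x$ is a fixed base point and $x'=\gamma x$. If $\rho$ fixes no point at infinity, this is Lemma \ref{lem_ams}.

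Assume that $\rho$ fixes $\xi\in\partial X$, and let $b$ be a Busemann function at $\xi$. It is $\mathcal{C}^2$, and its Hessian is nonnegative with kernel $\R\nabla b$ (see \cite{HI77}). The vector field $\nabla(b\circ\phi)$ descends to $M$, and
$$0=\int_M\dv\big(w\nabla(b\circ\phi)\big)\,d\!\vol_g=\int_M\tr(\phi^*\nabla^2b)\,w\,d\!\vol_g.$$
Hence $d\phi$ takes its values in $\R\nabla b$, and the image of $\phi$ lies in a single geodesic line ending at $\xi$. Each $\rho(\gamma)$ fixes $\xi$ and preserves the image of $\phi$, so it acts on this line by a translation. Therefore $d(\phi(x),\phi(\gamma x))=\ell_\rho(\gamma)\leq L(\rho)\,d(x,\gamma x)$.
\end{proof}

\section{The flow of a harmonic map} \label{sec:flow}

\subsection{Definition and invariant measure}

Let $\phi:\tM\to X$ be equivariant. The bundle $\phi^*TX$ descends to a Euclidean vector bundle $E\to M$ of rank $k$, with a metric connection induced by the Levi-Civita connection of $X$. Its unit sphere bundle $P\to M$ is a closed manifold.

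\begin{df}
Let $Y$ be the vector field on $P$ whose value at $(x,e)$ is the horizontal lift of $d\phi_x^*e\in T_xM$. We denote by $\Psi_t$ its flow, and we put $s(x,e)=|d\phi_x^*e|$.
\end{df}

An orbit of $\Psi_t$ lifts to a curve $(x(t),e(t))$ with $x(t)\in\tM$. Then $e$ is a parallel unit vector field along $y=\phi(x)$, and
\begin{equation} \label{eq:orbit}
\dot y=d\phi\,d\phi^*e,\qquad|\dot x|=s(x,e),\qquad\langle\dot y,e\rangle=s(x,e)^2.
\end{equation}

\begin{ex}
If $\phi$ is the identity of $X$, then $P=SM$ and $\Psi_t$ is the geodesic flow. If $\phi$ is a Riemannian submersion, then $\Psi_t$ is the restriction of the geodesic flow to horizontal vectors.
\end{ex}

Let $m_w$ be the probability measure on $P$ proportional to the product of $w\,d\!\vol_g$ with the round measure of the fibers. Averaging a quadratic form over the unit sphere gives
\begin{equation} \label{eq:average}
\int_Ps^2\,dm_w=\frac{\int_M|d\phi|^2w\,d\!\vol_g}{k\int_Mw\,d\!\vol_g}.
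\end{equation}

\begin{lem} \label{lem_invariant}
The divergence of $Y$ with respect to $m_w$ is the function $(x,e)\mapsto\langle\tau_w(\phi)(x),e\rangle$. Thus $\Psi_t$ preserves $m_w$ if and only if $\phi$ is $w$-harmonic.
\end{lem}

\begin{proof}
Fix $x_0\in M$ and a local orthonormal frame $(e_a)$ of $E$ whose covariant derivatives vanish at $x_0$. Writing $e=\sum_a\lambda_ae_a$ identifies $P$ locally with a product $U\times S^{k-1}$, on which $m_w$ is a product measure. We have
$$Y=\sum_a\lambda_a\,d\phi^*e_a+Y',$$
where $Y'$ is tangent to the spheres and depends linearly on the connection matrix. So $Y'$ vanishes on the whole sphere over $x_0$, and its divergence vanishes there too. At $(x_0,e)$, the divergence of $Y$ is therefore
$$\sum_a\lambda_a\,w^{-1}\dv(w\,d\phi^*e_a)=\sum_a\lambda_a\langle\tau_w(\phi),e_a\rangle. \qedhere$$
\end{proof}

\subsection{From a distance estimate to an energy estimate}

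\begin{pps} \label{pps_reduction}
Let $\phi$ be equivariant and $w$-harmonic. Assume that along every lifted orbit of $\Psi_t$ and for all $T>0$,
\begin{equation} \label{eq:progress}
d(y(0),y(T))\geq\int_0^T\langle\dot y,e\rangle\,dt.
\end{equation}
Then \eqref{eq:weighted} holds. Equality holds if and only if $d\phi\,d\phi^*=c^2\identity$ for a constant $c\geq0$, and then $c=L(\rho)$.
\end{pps}

\begin{proof}
Write $L=L(\rho)$. By \eqref{eq:orbit}, \eqref{eq:progress} and Corollary \ref{cor_coarse}, there is a constant $C$ such that, everywhere on $P$ and for all $T>0$,
$$\int_0^Ts^2\circ\Psi_t\,dt\leq L\int_0^Ts\circ\Psi_t\,dt+C.$$
We integrate against $m_w$, which is invariant by Lemma \ref{lem_invariant}, divide by $T$ and let $T\to+\infty$. This gives $\int s^2\,dm_w\leq L\int s\,dm_w$, or equivalently
\begin{equation} \label{eq:deficit}
\int_P(s-L)^2\,dm_w\leq L^2-\int_Ps^2\,dm_w.
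\end{equation}
The left-hand side is nonnegative, so \eqref{eq:weighted} follows from \eqref{eq:average}.

If equality holds in \eqref{eq:weighted}, then $s\equiv L$ by \eqref{eq:deficit}, which means that $d\phi\,d\phi^*=L^2\identity$. Conversely, suppose that $d\phi\,d\phi^*=c^2\identity$. Then $\phi$ is $c$-Lipschitz, so $L\leq c$. Since $|d\phi|^2=kc^2$, inequality \eqref{eq:weighted} gives $c\leq L$. Hence $c=L$ and equality holds.
\end{proof}

\section{Proof of the main result} \label{sec:proof_main}

\subsection{The integral bound}

We prove \eqref{eq:progress} in $\HH^k$. The estimate is a form of the reversed triangle inequality in de Sitter space, seen as the space of oriented hyperplanes of $\HH^k$.

\begin{pps} \label{pps_rolling_hyp}
Let $y:[0,T]\to\HH^k$ be a smooth curve and $e$ a parallel unit vector field along $y$, with $\langle\dot y,e\rangle\geq0$. Then \eqref{eq:progress} holds.
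\end{pps}

\begin{proof}
We view $\HH^k$ as a sheet of the hyperboloid $\langle y,y\rangle=-1$ in Minkowski space $\R^{k,1}$, and we put $a=\langle\dot y,e\rangle$. Since $e$ is parallel, its derivative in $\R^{k,1}$ is a multiple of $y$. Differentiating $\langle e,y\rangle=0$, we find $\dot e=a\,y$.

Let $r(t)=d(y(0),y(t))$ and $F(t)=-\langle e(t),y(0)\rangle$. We may write
$$y(0)=\cosh r(t)\,y(t)+\sinh r(t)\,v(t)$$
with $v(t)$ a unit tangent vector at $y(t)$. It follows that $|F|\leq\sinh r$ and that
$$F'=-a\,\langle y(t),y(0)\rangle=a\cosh r\geq a\sqrt{1+F^2},$$
where we used $a\geq0$. As $F(0)=0$, we conclude that
$$r(T)\geq\arsinh F(T)\geq\int_0^Ta\,dt. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By \eqref{eq:orbit}, Proposition \ref{pps_rolling_hyp} applies to every orbit of $\Psi_t$. The theorem is then Proposition \ref{pps_reduction} with $w=1$.
\end{proof}

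\begin{rmq} \label{rmq_weights}
The same proof gives \eqref{eq:weighted} for every weight $w$ and every equivariant $w$-harmonic map to $\HH^k$.
\end{rmq}

\subsection{The pointwise bound}

We now pass from all weights to all points, by duality.

\begin{proof}[Proof of Theorem \ref{thm_pointwise}]
Put $c=kL(\rho)^2+\varepsilon$, and assume that no smooth equivariant map satisfies $\max|d\phi|^2<c$.

\medskip

\textbf{Step 1:} A separating measure.

Let $\mathcal{K}$ be the set of functions $F\in\mathcal{C}^0(M)$ such that $F\geq|d\phi|^2$ for some smooth equivariant map $\phi$. If $(\phi_t)$ is the geodesic homotopy between two such maps and $v\in T\tM$, then $d\phi_t(v)$ is a Jacobi field. Hence $|d\phi_t|^2$ is convex in $t$, and $\mathcal{K}$ is convex.

By assumption, $\mathcal{K}$ is disjoint from the open convex set $\{F:\max F<c\}$. The Hahn--Banach theorem separates these sets by a nonzero measure $\nu$. This measure is positive, because the second set is stable under subtraction of nonnegative functions. After normalization, $\nu$ is a probability measure with
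\begin{equation} \label{eq:separation}
\int_M|d\psi|^2\,d\nu\geq c\quad\text{for every smooth equivariant map }\psi.
\end{equation}

\medskip

\textbf{Step 2:} Smoothing.

We use Karcher's mollifier \cite{Kar77}. Let $\chi$ be a smooth radial probability density supported in the unit ball of $\R^n$, where $n=\dim M$, and let $r>0$ be smaller than the injectivity radius of $M$. Given an equivariant map $\phi$, let $\phi^r(x)$ be the barycenter of $v\mapsto\phi(\exp_xrv)$ for the measure $\chi(v)dv$ on $T_x\tM$. The map $\phi^r$ is smooth and equivariant.

When $x$ moves with velocity $\xi$ and $v$ is parallel, the point $\exp_xrv$ moves with velocity $J_v\xi$. By the Jacobi equation, the linear map $J_v$ satisfies $\|J_v\|^2\leq1+Cr^2$, where $C$ depends only on $g$. By \eqref{eq:barycenter},
$$|d\phi^r(\xi)|\leq\int|d\phi(J_v\xi)|\,\chi(v)\,dv.$$
We square, apply the Cauchy--Schwarz inequality and sum over an orthonormal basis. This gives
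\begin{equation} \label{eq:smoothing}
|d\phi^r|^2(x)\leq(1+Cr^2)\int_Mq_r(x,x')\,|d\phi|^2(x')\,d\!\vol_g(x').
\end{equation}
Here $q_r(x,\cdot)$ is the density of the image of $\chi(v)dv$ under $v\mapsto\exp_xrv$. It is smooth in both variables and does not depend on $\phi$.

\medskip

\textbf{Step 3:} Choice of the weight.

The function $w=r+\int_Mq_r(x,\cdot)\,d\nu(x)$ is smooth and positive, with integral $1+r\vol(g)$. Let $\phi$ be an equivariant $w$-harmonic map, given by Lemma \ref{lem_existence}. By \eqref{eq:separation}, \eqref{eq:smoothing} and Remark \ref{rmq_weights},
\begin{align*}
c\leq\int_M|d\phi^r|^2\,d\nu&\leq(1+Cr^2)\int_M|d\phi|^2w\,d\!\vol_g\\
&\leq(1+Cr^2)(1+r\vol(g))\,kL(\rho)^2.
\end{align*}
This is impossible for $r$ small.
\end{proof}

\section{Proofs of the generalizations} \label{sec:generalizations}

\subsection{Targets of variable curvature}

Let $X$ be a pointwise $\delta$-pinched Hadamard manifold. For $y,z\in X$, we write $Z=\exp_y^{-1}z$ and $r=|Z|$, and we denote by $\mathcal{H}$ the Hessian at $y$ of $\frac12d(\cdot,z)^2$, seen as an endomorphism of $T_yX$. Recall that $\mathcal{H}Z=Z$, that $\mathcal{H}=\identity$ when $z=y$, and that $\nabla_\xi Z=-\mathcal{H}\xi$ when $z$ is fixed.

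\begin{lem} \label{lem_hessian}
Let $y\neq z$, and let $\bar\kappa$ be the maximum of $\kappa$ on the segment $[z,y]$. There is $\mu\in[0,\bar\kappa r^2/3]$ such that the eigenvalues of $\mathcal{H}-\identity$ on $Z^\perp$ lie in $[\delta\mu,\mu]$.
\end{lem}

\begin{proof}
Let $\sigma:[0,r]\to X$ be the unit speed geodesic from $z$ to $y$. For $\lambda\in[0,1]$, set
$$I(\lambda)=\inf\left\{\int_0^r\big(j'^2+\lambda\,\kappa(\sigma)j^2\big)\,dt\ :\ j(0)=0,\ j(r)=1\right\}.$$
Then $I(0)=1/r$, and the test function $j=t/r$ gives $I(1)\leq1/r+\bar\kappa r/3$. So $\mu=rI(1)-1$ lies in $[0,\bar\kappa r^2/3]$. The function $I$ is an infimum of affine functions of $\lambda$, hence is concave, and therefore $rI(\delta)-1\geq\delta\mu$.

Let $\xi\in Z^\perp$ be a unit vector. The number $\langle\mathcal{H}\xi,\xi\rangle/r$ is the minimum of the index form of $\sigma$ over the normal fields $J$ with $J(0)=0$ and $J(r)=\xi$. Taking for $J$ a function times a parallel field shows that this minimum is at most $I(1)$. Comparing $J$ with $j=|J|$ shows that it is at least $I(\delta)$.
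\end{proof}

\begin{pps} \label{pps_rolling_pinched}
Let $y:[0,T]\to X$ be a smooth curve and $e$ a parallel unit vector field along $y$, such that
\begin{equation} \label{eq:angle}
\langle\dot y,e\rangle\geq\frac{1-\delta}{1+\delta}\,|\dot y|.
\end{equation}
Then \eqref{eq:progress} holds.
\end{pps}

\begin{proof}
Put $a=\langle\dot y,e\rangle\geq0$ and $A=\int_0^Ta\,dt$. Suppose that $A>0$ and that $d(y(0),y(T))=\theta A$ with $0\leq\theta<1$. Let $z(t)$ run along the geodesic segment from $y(0)$ to $y(T)$ with speed $\theta a(t)$, and consider
$$G(t)=\langle Z,e\rangle,\qquad Z=\exp_{y(t)}^{-1}z(t).$$
This function vanishes at $t=0$ and at $t=T$. Since $\exp_y^{-1}$ is $1$-Lipschitz and $e$ is parallel,
\begin{equation} \label{eq:G}
G'\leq-\langle\mathcal{H}\dot y,e\rangle+\theta a.
\end{equation}

We claim that $\langle\mathcal{H}\dot y,e\rangle\geq a-C|G|$ on $[0,T]$, for some constant $C$. This is clear at the times when $Z=0$. At the other times, let $\mu$ be given by Lemma \ref{lem_hessian} and put
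$$\mathcal{E}=\mathcal{H}-\identity+\frac{\mu}{r^2}\langle Z,\cdot\rangle Z.$$
This operator is symmetric, with all its eigenvalues in $[\delta\mu,\mu]$. It therefore differs from $\frac{(1+\delta)\mu}{2}\identity$ by an operator of norm at most $\frac{(1-\delta)\mu}{2}$. By \eqref{eq:angle},
$$\langle\mathcal{E}\dot y,e\rangle\geq\frac\mu2\big((1+\delta)a-(1-\delta)|\dot y|\big)\geq0.$$
Hence
$$\langle\mathcal{H}\dot y,e\rangle=a+\langle\mathcal{E}\dot y,e\rangle-\frac{\mu}{r^2}\langle Z,\dot y\rangle\,G\geq a-\frac{\bar\kappa\,r\,|\dot y|}{3}\,|G|,$$
and the claim follows by compactness of $[0,T]$.

Let $\beta=C\operatorname{sign}(G)$ and $B(t)=\int_0^t\beta$. By \eqref{eq:G} and the claim, we have $G'\leq-(1-\theta)a+\beta G$. The function $e^{-B}G$ is Lipschitz, so we may integrate:
$$0=\big[e^{-B}G\big]_0^T\leq-(1-\theta)\int_0^Te^{-B}a\,dt<0.$$
This is a contradiction.
\end{proof}

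\begin{proof}[Proof of Theorem \ref{thm_pinched}]
By Propositions \ref{pps_reduction} and \ref{pps_rolling_pinched}, it suffices to check \eqref{eq:angle} for $\dot y=Qe$, where $Q=d\phi\,d\phi^*$. This is clear if $\delta=1$, and at the points where $Q=0$. Otherwise, the eigenvalues of $Q$ lie in $[q,K^2q]$ for some $q>0$, with $K=K(\delta)$. So $(Q-q)(K^2q-Q)$ is nonnegative, and
$$(1+K^2)\,q\,\langle Qe,e\rangle\geq|Qe|^2+K^2q^2\geq2Kq\,|Qe|.$$
It remains to observe that $\dfrac{2K}{1+K^2}=\dfrac{1-\delta}{1+\delta}$.
\end{proof}

\subsection{Lengths and volumes}

\begin{proof}[Proof of Theorem \ref{thm_mls}]
We lift $\phi$ to an equivariant map with values in $X=(\tM,g_0)$. Since $\ell_g\geq\ell_{g_0}$, the deck action on $X$ has $L\leq1$. Let $\|\cdot\|_p$ denote the $L^p$ norm for the normalized volume of $g$. Theorem \ref{thm_pinched} with $w=|d\phi|^{p-2}$, followed by H\"older's inequality, gives
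\begin{equation} \label{eq:holder}
\|d\phi\|_p^p\leq\frac{nL^2}{\vol(g)}\int_M|d\phi|^{p-2}\,d\!\vol_g\leq n\,\|d\phi\|_p^{p-2}.
\end{equation}
Thus $\|d\phi\|_p\leq\sqrt n$. A local isometry of closed manifolds which is homotopic to the identity is a one-sheeted covering. So in both items it is enough to show that $\phi$ is a local isometry.

\smallskip

(1) The map $\phi$ is surjective, because its degree modulo $2$ is one. By the inequality of arithmetic and geometric means,
$$\vol(g_0)\leq\int_M|\Jac\phi|\,d\!\vol_g\leq\left(\frac{\|d\phi\|_n}{\sqrt n}\right)^n\vol(g)\leq\vol(g),$$
where we used $\|d\phi\|_n\leq\|d\phi\|_p$. If the volumes are equal, then $\|d\phi\|_p=\sqrt n$, so both inequalities in \eqref{eq:holder} are equalities. The second one gives $L=1$. The first one then gives $d\phi\,d\phi^*=\identity$, by the equality case of Theorem \ref{thm_pinched}.

\smallskip

(2) We use the lower bound of Croke and Fathi \cite{CF90}, whose proof in this setting we recall. The space $(\tM,g)$ is equivariantly quasi-isometric to $X$. So it is Gromov hyperbolic, and $\Gamma$ fixes no point of its boundary. As $\ell_g\leq\ell_{g_0}$, Lemma \ref{lem_ams} and the compactness of $M$ give
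$$\forall x,x'\in\tM,\quad d_g(x,x')\leq d_{g_0}(\phi(x),\phi(x'))+C.$$
The geodesics of $(\tM,g)$ are minimizing, since $g$ has no conjugate points. If $\varphi_t$ denotes the geodesic flow of $g$ on the unit tangent bundle $SM$, it follows that
$$\forall v\in SM,\ \forall T>0,\quad T\leq\int_0^T|d\phi(\varphi_tv)|\,dt+C.$$
We integrate against the Liouville probability measure $m$, divide by $T$ and let $T\to+\infty$. This gives $\int|d\phi(v)|\,dm\geq1$. On the other hand,
$$\int_{SM}|d\phi(v)|^2\,dm=\frac1n\|d\phi\|_2^2\leq\frac1n\|d\phi\|_p^2\leq1.$$
Hence $\int(|d\phi(v)|-1)^2\,dm\leq0$, and $\phi$ is a local isometry.
\end{proof}

\subsection{Nearby conformal classes}

\begin{proof}[Proof of Corollary \ref{cor_conformal}]
Let $n=\dim M$, and choose $\delta>0$ such that $g_0$ is pointwise $\delta$-pinched. For a vector field $V$, put $\phi_V(x)=\exp^{g_0}_xV(x)$. When $d\phi_V$ vanishes nowhere, the map $\phi_V:(M,h)\to(M,g_0)$ is $n$-harmonic if and only if
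$$\tr_h\nabla d\phi_V+\frac{n-2}{2}\,d\phi_V\big(\nabla^h\log|d\phi_V|_h^2\big)=0.$$
We carry the left-hand side back to $T_xM$ by parallel transport along $t\mapsto\exp_x^{g_0}tV(x)$, and call the result $\mathcal{T}(h,V)$. This defines a $\mathcal{C}^1$ map from a neighborhood of $(g_0,0)$ in $\mathcal{C}^{1,\alpha}\times\mathcal{C}^{2,\alpha}$ to the space of $\mathcal{C}^{0,\alpha}$ vector fields. We have $\mathcal{T}(g_0,0)=0$, and the partial differential in $V$ at this point is
$$\mathcal{D}V=-\nabla^*\nabla V+\Ric(V)+\frac{n-2}{n}\nabla\dv V.$$
The operator $\mathcal{D}$ is elliptic and self-adjoint. For $V\neq0$,
$$-\int_M\langle\mathcal{D}V,V\rangle=\int_M\Big(|\nabla V|^2-\Ric(V,V)+\frac{n-2}{n}(\dv V)^2\Big)>0,$$
so $\mathcal{D}:\mathcal{C}^{2,\alpha}\to\mathcal{C}^{0,\alpha}$ is an isomorphism.

By the implicit function theorem, every metric $h$ close to $g_0$ in $\mathcal{C}^{1,\alpha}$ admits a solution $V$ of $\mathcal{T}(h,V)=0$, and $V\to0$ in $\mathcal{C}^{2,\alpha}$ as $h\to g_0$. If $h$ is smooth, so is $V$, by elliptic regularity. Since $K(\delta)>1$, we may choose $\mathcal{U}$ so that, for $h\in\mathcal{U}$, the map $\phi_V$ is a diffeomorphism of distortion at most $K(\delta)$.

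Neither the $n$-energy nor the distortion changes when $h$ is replaced by $g=e^{2u}h$. Hence $\phi_V:(M,g)\to(M,g_0)$ is $n$-harmonic, homotopic to the identity, and of distortion at most $K(\delta)$. We conclude by Theorem \ref{thm_mls} with $p=n$.
\end{proof}

\end{document}
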